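\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\f}{\boldsymbol f}
\newcommand{\g}{\boldsymbol g}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\hh}{\widehat h}
\DeclareMathOperator{\ord}{ord}

\title[Optimal measures for values of Mahler functions]{Optimal algebraic independence measures for values of Mahler functions at several points}
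\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Adamczewski and Faverjon \cite{Add} proved that transcendental values of $M$-functions at pairwise multiplicatively independent algebraic points are algebraically independent. In this note we prove a quantitative extension of their theorem, with the best possible order of growth for the exponent.

An \emph{$M_q$-function} is a series $f\in\Qb[[z]]$ such that $f(z),f(z^q),f(z^{q^2}),\ldots$ are linearly dependent over $\Qb(z)$. Its values at algebraic points $\alpha$, $0<|\alpha|<1$, that are not poles are called \emph{$M$-values}. We write $H(P)$ for the largest modulus of a coefficient of a polynomial $P$.

\begin{thm}\label{thm:main}
For $1\le i\le r$, let $f_i$ be an $M_{q_i}$-function, $q_i\ge2$, and let $\xi_i=f_i(\alpha_i)$ be an $M$-value. Assume that
\begin{itemize}
\item[\rm(H)] $q_i$ and $q_j$ are multiplicatively dependent whenever $\alpha_i$ and $\alpha_j$ are.
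\end{itemize}
Let $\tau$ be the transcendence degree of $\mathbb Q(\xi_1,\ldots,\xi_r)$. Then there exist $C>0$ and, for every $d\ge1$, a number $c(d)>0$ such that every $P\in\Z[X_1,\ldots,X_r]$ of degree at most $d$ satisfies
\[
P(\xi_1,\ldots,\xi_r)=0\qquad\text{or}\qquad |P(\xi_1,\ldots,\xi_r)|\ge c(d)\,H(P)^{-Cd^{\tau}}.
\]
\end{thm}

By Dirichlet's box principle, $d^\tau$ cannot be replaced by $o(d^\tau)$ when $\tau\geq1$. Condition (H) holds if all the $q_i$ are equal, whatever the points. It also holds if the points are pairwise multiplicatively independent, whatever the $q_i$. The theorem of \cite{Add} therefore takes the following form.

\begin{coro}
Let $\mathbb K\subseteq\Qb$ be a field containing the $\alpha_i$ and the coefficients of the $f_i$. If the $\alpha_i$ are pairwise multiplicatively independent and no $\xi_i$ lies in $\mathbb K$, then $|P(\xi_1,\ldots,\xi_r)|\ge c(d)H(P)^{-Cd^r}$ for all nonzero $P\in\Z[X_1,\ldots,X_r]$ of degree at most $d$.
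\end{coro}

For example, three irrational numbers that are automatic in the bases $2$, $5$ and $10$ have the measure $c(d)H^{-Cd^3}$.

The relations between arbitrary $M$-values are described by the linear disjointness theorem of \cite{Disj}, which is not quantitative. The strongest general measure we know of is that of \cite{Liou}, which extends results of Becker \cite{Be91} and Nishioka \cite{Ni91}. It concerns a single $q$ and a single point. Its exponent is $Cd^{\tau'}$, where $\tau'$ is the transcendence degree of \emph{all} the functions $f_i(z^{q^\ell})$, and $\tau'$ may be much larger than $\tau$. Thus Theorem~\ref{thm:main} is new even for $r=1$, where it gives the following statement about Mahler's classification.

\begin{coro}\label{cor:S}
Every transcendental $M$-value is an $S$-number. In particular, every irrational automatic real number is an $S$-number.
\end{coro}

The first assertion is conjectured in \cite[\S2]{EM}. The second one is Becker's conjecture (see \cite{AB11,Ng}). It follows from the first because irrational automatic numbers are $M$-values and are transcendental \cite{AB07}.

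We expect Theorem~\ref{thm:main} to hold without (H), but we do not prove this. Without (H), we obtain the same inequality with an exponent that need not be optimal.

\begin{thm}\label{thm:all}
For arbitrary $M$-values $\xi_1,\ldots,\xi_r$, the conclusion of Theorem~\ref{thm:main} holds for some integer $\tau$. Consequently, the field generated by all $M$-values contains no $U$-number, and in particular no Liouville number.
\end{thm}

In contrast with \cite{Liou}, our constants $c(d)$ are not effective.

\medskip

The proof has two parts. At a single point, we treat the entries of the iterated Mahler matrix as new variables. This device comes from \cite{Ann} and is close to Chudnovsky's graded Pad\'e approximation \cite{Ch}. Combined with a theorem of Ghioca and Xie \cite{GX}, it gives a multiplicity estimate that involves only the values under consideration. We then combine the different points by the subspace theorem. Here we borrow from Corvaja and Zannier \cite{CZ} the idea of applying that theorem to power series at $S$-units, and from the theory of moving targets \cite{RV} the idea of multiplying the unknowns by many monomials. The linear form $\varphi$ used below plays the part of the cone lemma of \cite{Add}. The multivariate lifting and purity theorems of \cite{Ann} are not used.

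\section{Proof of Theorem \ref{thm:main}}

\subsection{Auxiliary results}

Let $K\subset\C$ be a number field. Its absolute values $\|\cdot\|_p$ are normalized so that the product formula holds and $h(x)=\sum_p\log\max(1,\|x_1\|_p,\ldots,\|x_D\|_p)$ is the absolute height of a tuple $x$. The height of a polynomial is that of its tuple of coefficients. The inclusion $K\subset\C$ defines a place $p_0$, with $\|x\|_{p_0}=|x|^\varrho$ for some $\varrho>0$. We use this formula for all $x\in\C$.

Recall that an $M$-function converges near $0$ and has its coefficients in a number field. Consider a Mahler system
\begin{equation}\label{eq:sys}
\f(z)=A(z)\f(z^q),\qquad A\in{\rm GL}_m(K(z)),\quad \f\in K[[z]]^m.
\end{equation}
A point $\alpha\in K$, $0<|\alpha|<1$, is \emph{regular} if $A$ is defined and invertible at every $\alpha^{q^k}$. Put $A_k(z)=A(z)A(z^q)\cdots A(z^{q^{k-1}})$. At a regular point, $\f(\alpha)=A_k(\alpha)\f(\alpha^{q^k})$ and $h(A_k(\alpha))=O(q^k)$.

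We shall use three known theorems.

\smallskip
\noindent(DML) \emph{Let $\alpha$ be regular, let $Y_0$ be a $t\times m$ matrix over $\Qb$, and let $G\in\Qb[Y,z]$. The integers $k$ with $G(Y_0A_k(\alpha),\alpha^{q^k})=0$ form the union of a finite set and finitely many arithmetic progressions.}

This is the dynamical Mordell--Lang conjecture for the skew-linear map $(Y,z)\mapsto(YA(z),z^q)$, proved in \cite{GX}.

\smallskip
\noindent(P) \emph{Let $\theta\in\C^t$ have algebraically independent coordinates and let $Q>1$. There exists $C=C(\theta,K,Q)$ with the following property. Let $d\ge1$ and $\sigma,\rho>0$. Assume that, for every large $k$, some $P_k\in K[X_1,\ldots,X_t]$ satisfies}
\[
\deg P_k\le d,\qquad h(P_k)\le\sigma Q^k,\qquad e^{-4\rho Q^k}\le|P_k(\theta)|\le e^{-\rho Q^k}.
\]
\emph{Then $\rho\le Cd^t\sigma$.}

This is Philippon's criterion \cite[Th\'eor\`eme 2.11]{Ph} for a constant degree function and with $S(k)$ and $R(k)$ proportional to $\rho Q^k$. Indeed, when $\rho/\sigma$ is large, $P_k$ has no zero within distance $e^{-5\rho Q^k}$ of $\theta$.

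\smallskip
\noindent(S) \emph{Let $S$ be a finite set of places containing the archimedean ones, and let $\varepsilon>0$. For $p\in S$, let $L_{p,1},\ldots,L_{p,D}$ be independent linear forms on $K^D$. Outside finitely many proper subspaces of $K^D$,}
\[
\sum_{p\in S}\sum_j\log\|L_{p,j}(x)\|_p+D\sum_{p\notin S}\log\max_j\|x_j\|_p\ge-\varepsilon h(x).
\]

This is the subspace theorem \cite[\S7.2]{BG}. We also use its consequence \cite[\S7.4]{BG}: an equation $a_1x_1+\cdots+a_Dx_D=0$ has, up to proportionality, only finitely many solutions in $S$-units with no vanishing proper subsum.

\begin{lem}\label{lem:blocks}
Consider finitely many $M$-values $f_j(\alpha_j)$ such that the $q_j$ are pairwise multiplicatively dependent, and so are the $\alpha_j$. Then these values are coordinates of $\f(\beta)$ for a system \eqref{eq:sys} and a regular point $\beta$, where $q$ is multiplicatively dependent with the $q_j$, and $\beta$ with the $\alpha_j$.
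\end{lem}

\begin{proof}
We may assume that the $q_j$ are equal, and write $\alpha_j=\zeta_j\beta^{n_j}$ with roots of unity $\zeta_j$ and integers $n_j\ge1$. By \cite[Lemma 4]{Add}, $f_j(\zeta_jz)$ is an $M_{q_j}$-function, and hence so is $f_j(\zeta_jz^{n_j})$. By \cite[Lemma 11.1]{Ann}, its value at $\beta$ is a coordinate of the value of a solution of a $q_j^{\ell}$-Mahler system that is regular at $\beta$, for some $\ell\geq 1$. Iterate these systems to obtain a common $\ell$, and take their direct sum.
\end{proof}

\subsection{A multiplicity estimate at one point}\label{sec:one}

In this subsection and the next, we fix a system \eqref{eq:sys} and a regular point $\alpha$. We assume that the vector $\theta$ of the first $t\ge1$ coordinates of $\f(\alpha)$ has algebraically independent entries.

Let $Y$ be a $t\times m$ matrix of indeterminates and put $g=Y\f(z)$. Let $Y_k$ consist of the first $t$ rows of $A_k(\alpha)$, and put $z_k=\alpha^{q^k}$ and $x_k=(Y_k,z_k)$. Then
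\[
g(x_k)=\theta,\qquad h(x_k)=O(q^k).
\]
Replacing $\f(z)$, $A(z)$, $\alpha$ by $\f(z^e)$, $A(z^e)$, $\alpha^{1/e}$, and enlarging $K$, changes neither $\theta$ nor $Y_k$.

\begin{lem}\label{lem:orbit}
After such a replacement, there is an infinite arithmetic progression $\cP$ with the following properties.
\begin{itemize}
\item[\rm(i)] A polynomial that vanishes at $x_k$ for infinitely many $k\in\cP$ does so for all $k\in\cP$.
\item[\rm(ii)] The quotient $R$ of $K(z)[Y]$ by the ideal generated by these polynomials is geometrically integral over $K(z)$.
\end{itemize}
\end{lem}

\begin{proof}
Among all infinite progressions, choose $\cP$ so that the Zariski closure $X$ of $\{x_k:k\in\cP\}$ is minimal. Then (i) follows from (DML). It implies that $X$ is irreducible over $\Qb$.

Let $b$ be the common difference of $\cP$ and put $Q=q^b$. For generic $z$, the map $Y\mapsto YA_b(z)$ embeds the fibre $X_z$ into $X_{z^Q}$. These fibres are equidimensional, with the same dimension and the same number $e$ of geometric components. So the embedding is an isomorphism.

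The components define a connected cover of $\mathbb P^1$ of degree $e$, which is therefore isomorphic to its pull-back by $z\mapsto z^Q$. Its branch points in $\mathbb G_m$ form a finite set equal to its own preimage under this map. This set must be empty, so the cover is $z\mapsto z^e$.

Hence the pull-back of $X$ by $z\mapsto z^e$ has $e$ components, each with geometrically integral generic fibre. Make the replacement with this $e$, and choose a subprogression of $\cP$ with minimal closure. This closure is irreducible and, by (i), dominates $X$. So it is one of these components.
\end{proof}

Let $R_\delta\subset R$ be the image of the polynomials of degree at most $\delta$ in $Y$, and put $T_\delta=\dim_{K(z)}R_\delta$. For large $\delta$, $T_\delta$ is a polynomial in $\delta$. In particular, $T_{2\delta}\le C_0T_\delta$ for all $\delta$, for some integer $C_0$.

Choose bases $\fB_0\subset\fB_1\subset\cdots$ of the spaces $R_\delta$ consisting of monomials in $Y$. Coordinates will refer to these bases. Put $\widehat R_\delta=R_\delta\otimes_{K(z)}K((z))$. For $G\in\widehat R_\delta$, let $\ord G$ be the least order at $z=0$ of its coordinates. We call $G$ \emph{convergent} if its coordinates are convergent. In that case $G(x_k)$ is defined for large $k\in\cP$.

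The constants $C_0,C_1,\ldots$ depend only on the system, $\alpha$, $K$ and $\cP$. The letter $c$ denotes varying constants that may also depend on $d$ and $\delta$.

For nonzero $G,G'\in\widehat R_\delta$, we have
\begin{equation}\label{eq:mult}
|\ord(GG')-\ord G-\ord G'|\le c.
\end{equation}
The lower bound on $\ord(GG')$ is clear. For the upper bound, note that the coordinates of $GG'$ are bilinear forms over $K(z)$. By (ii), they have no common zero with $G,G'\ne0$ over the algebraic closure. By the Nullstellensatz, for some $N$, the $N$th power of any product of a coordinate of $G$ and a coordinate of $G'$ is a combination of these forms with coefficients of bidegree $(N-1,N-1)$. Taking orders gives the bound.

By (i) and Liouville's inequality, there is an integer $C_1$ with the following property. If $G\in R_\delta$ is nonzero and its coordinates are polynomials of degree at most $N$, with $N>\delta$, then
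\begin{equation}\label{eq:liou}
|G(x_k)|\ge|z_k|^{C_1N}\qquad\text{for large }k\in\cP.
\end{equation}

The next proof uses the auxiliary function of \cite{Ann}.

\begin{lem}\label{lem:size}
For every $\delta$, there exists $c$ such that every nonzero convergent $G\in\widehat R_\delta$ satisfies
\[
|z_k|^{\ord G+c}\le|G(x_k)|\le|z_k|^{\ord G-c}\qquad\text{for large }k\in\cP.
\]
\end{lem}

\begin{proof}
The upper bound follows from $h(x_k)=O(q^k)$. For the lower bound, we may assume that $\ord G=0$. Put $s=C_0(C_1+2)$, and let $N$ be large in terms of $\delta$ only. We look for $p_0,\ldots,p_s\in R_{s\delta}$, not all zero, whose coordinates are polynomials of degree less than $N$, such that
\[
\ord\sum_jp_jG^j\ge(C_1+2)N.
\]
There are $(s+1)NT_{s\delta}$ unknowns in $K$. The number of equations is at most $T_{2s\delta}((C_1+2)N+c)\le T_{s\delta}(sN+C_0c)$, so a solution exists.

Let $j$ be minimal with $p_j\ne0$, and put $E=p_j+p_{j+1}G+\cdots+p_sG^{s-j}$. By \eqref{eq:mult}, $\ord E\ge(C_1+2)N-c$. Hence $|E(x_k)|\le\frac12|z_k|^{C_1N}$ for large $k$. On the other hand, $|E(x_k)-p_j(x_k)|\le|z_k|^{-c}|G(x_k)|$. Applying \eqref{eq:liou} to $p_j$, we get $|G(x_k)|\ge\frac12|z_k|^{C_1N+c}$.
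\end{proof}

\begin{lem}\label{lem:zero}
There is an integer $C_2\geq 1$ with the following property. Let $d\ge1$, and let $N$ be large in terms of $d$ and $\delta$. Let $p_\nu\in R_\delta$, for $\nu\in\mathbb N^t$ with $|\nu|\le d$, be not all zero, with polynomial coordinates of degree at most $N$. Then
\[
\ord\sum_\nu p_\nu g^\nu\le C_2d^tN.
\]
\end{lem}

\begin{proof}
Put $G=\sum p_\nu g^\nu$ and $P_k=\sum p_\nu(x_k)X^\nu$. For large $k\in\cP$, we have $P_k\ne0$ and $P_k(\theta)=G(x_k)$, so that $G\neq0$. Also, $h(P_k)=O(Nq^k)$ for large $k$, with an implied constant independent of $d$, $\delta$ and $N$.

Let $c$ be given by Lemma~\ref{lem:size} for $\delta+d$. If $\ord G<2c$, there is nothing to prove. Otherwise,
\[
|z_k|^{2\ord G}\le|P_k(\theta)|\le|z_k|^{(\ord G)/2}
\]
for all large $k\in\cP$, and we apply (P) along $\cP$.
\end{proof}

\subsection{Existence of suitable Pad\'e approximants}

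We now dualize Lemma~\ref{lem:zero}. Let $\g$ be the row vector $(g^\nu)_{|\nu|\le d}$, and let $M$ be its length.

\begin{prop}\label{prop:pade}
There exists $C_3$ with the following property. For every $d\ge1$ and $\varepsilon>0$, there exists $\delta\ge d$ such that, for every large integer $\eta$, we have an identity of $M\times M$ matrices over $\widehat R_\delta$,
\begin{equation}\label{eq:pade}
\Delta\,{\rm I}=a\,\g+E^-+E^+,
\end{equation}
in which all entries are convergent and, with $w=C_3d^t\eta$:
\begin{itemize}
\item[\rm(a)] $\Delta\in R_\delta$ is nonzero and has polynomial coordinates of degree at most $\varepsilon\eta$;
\item[\rm(b)] $a$ is a column vector with entries in $R_{\delta-d}$, whose coordinates are Laurent polynomials with exponents at least $-w$;
\item[\rm(c)] the exponents of $z$ in the coordinates of $E^-$ lie in $[-w,-\eta]$, and those in the coordinates of $E^+$ are at least $\eta$.
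\end{itemize}
\end{prop}

\begin{proof}
Put $T'=T_{\delta+d}-T_{\delta-d}$. Choose $\delta\ge d$ so large that $9MC_2d^tT'<\varepsilon T_\delta$, and put $w_0=3C_2d^t\eta$.

Let $\mathcal W\subset\widehat R_\delta^M$ be the $K$-space of row vectors $a\g+e^-+e^+$. Here the exponents of $e^-$ are at most $-\eta$, those of $e^+$ are at least $\eta$, and the coordinates of $a\in R_{\delta-d}$ are Laurent polynomials with exponents at least $-w_0$. We claim that
\begin{equation}\label{eq:codim}
\operatorname{codim}\mathcal W\le3T'w_0.
\end{equation}

There is a $K(z)$-linear form $\Lambda$ on $R_{2\delta}$ such that the pairing $\Lambda(GG')$ is nondegenerate on $R_\delta$. Indeed, over the algebraic closure of $K(z)$, one can take the sum of the evaluations at $T_\delta$ points where the evaluation matrix of $\fB_\delta$ is invertible. Nondegeneracy is an open condition, so it can also be achieved over $K(z)$. Dividing $\Lambda$ by a polynomial, we may assume that the dual basis $(b^*)$ of $\fB_\delta$ has polynomial coordinates. We extend $\Lambda$ by $K((z))$-linearity.

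A $K$-linear form that vanishes on $\mathcal W$ sends $(e_\nu)$ to the constant term of $\sum_\nu\Lambda(p_\nu e_\nu)$. Here $p_\nu=\sum_bp_{\nu,b}(z)b^*$, for unique Laurent polynomials $p_{\nu,b}$ with exponents in $(-\eta,\eta)$. Put $G=\sum p_\nu g^\nu\in\widehat R_{\delta+d}$, so that $\ord G\ge-\eta-c$. Vanishing on the vectors $a\g$ means that $\Lambda(bG)$ has order greater than $w_0$ for all $b\in\fB_{\delta-d}$.

The forms $G\mapsto\Lambda(bG)$, $b\in\fB_{\delta-d}$, are independent on $R_{\delta+d}$. Complete them to a basis of the dual space by $T'$ coordinate forms. Requiring these $T'$ coordinates of $G$ to have order greater than $w_0$ imposes at most $3T'w_0$ linear conditions. Under these conditions, $\ord G\ge w_0-c$, so $\ord(z^\eta G)>w_0$. But the $z^\eta p_\nu$ have polynomial coordinates of degree at most $3\eta$. By Lemma~\ref{lem:zero}, they are all zero. This proves \eqref{eq:codim}.

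The elements of $R_\delta$ with polynomial coordinates of degree at most $\varepsilon\eta$ form a $K$-space of dimension at least $\varepsilon\eta T_\delta>3MT'w_0$. So there is a nonzero such $\Delta$ for which all the rows of $\Delta\,{\rm I}$ belong to $\mathcal W$. This gives \eqref{eq:pade}. The identity itself shows that $E^+$ is convergent and that the exponents of $E^-$ are at least $-w_0-c\ge-2w_0$. We take $C_3=6C_2$.
\end{proof}

\subsection{An application of the subspace theorem}\label{sec:sub}

To avoid repeated extraction of subsequences, we fix a nonprincipal ultrafilter on $\mathbb N$, along which all limits are taken. Let ${}^*K\subset{}^*\C$ be the corresponding ultrapowers. These are the fields of sequences $(x_\ell)$, two sequences being identified if they agree on a set of the ultrafilter.

Given real numbers $\lambda_\ell\to\infty$, put
\[
v_p(x)=-\lim\lambda_\ell^{-1}\log\|x_\ell\|_p,\qquad \hh(x)=\lim\lambda_\ell^{-1}h(x_\ell).
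\]
On elements of finite height, each $v_p$ is a valuation that is trivial on $K$. We write $v=v_{p_0}$, which is also defined on ${}^*\C$. The valuation of a vector is the least valuation of its entries.

Let $S$ be as in (S), and let $z_1,\ldots,z_n\in{}^*K$ be $S$-units of finite height with $\omega_i:=v(z_i)>0$. For $\mu\in\Z^n$, put
\[
\omega^p(\mu)=v_p(z^\mu),\qquad\omega(\mu)=v(z^\mu)=\sum_i\omega_i\mu_i,\qquad|\mu|=\sum_i\omega_i|\mu_i|.
\]
By the product formula, $\sum_{p\in S}\omega^p=0$. Let $\varphi_1>\cdots>\varphi_n$ be real numbers with mutual differences at least $1$, and with $\varphi_1=0$ if $n=1$. Assume that $(1+|\varphi_i|)\omega_i\le1$ for all $i$, and put $\varphi(\mu)=\sum_i\varphi_i\omega_i\mu_i$.

Finally, let $y_1,\ldots,y_m\in{}^*K$ and $\delta_1,\ldots,\delta_m\in\mathbb N$. We assume that one of the following conditions holds:
\begin{itemize}
\item[(A)] $\varphi=\sum_{p\in S}\gamma_p\omega^p$ for real numbers $\gamma_p$ with $\sum|\gamma_p|\le\gamma$;
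\item[(B)] $m=0$, and $\varphi(\mu)=0$ whenever $z^\mu\in K$.
\end{itemize}
In case (B), we set $\gamma=0$.

\begin{prop}\label{prop:sub}
There exists $\varepsilon_0\in(0,\frac12)$, depending only on $m$, $n$ and $\gamma$, with the following property. Let $\Theta\ge4$ be an integer and let $\bu\in{}^*K^M$ be nonzero, with
\[
\hh(\bu)\le\varepsilon_0,\qquad\sum_l\delta_l\hh(y_l)\le\varepsilon_0\Theta^{-2}.
\]
Let $\mathcal K\subset\Z^n$ be a finite set, each element $\kappa$ of which satisfies $|\kappa|\le\Theta$, $|\varphi(\kappa)|\le\Theta$, and
\begin{equation}\label{eq:shift}
\omega(\kappa)\le-3\qquad\text{or}\qquad\varphi(\kappa)\ge1.
\end{equation}
For $\kappa\in\mathcal K$, let $E_\kappa$ be an $M\times M$ matrix whose entries are $K$-linear combinations of the $y^a$ with $0\le a_l\le\delta_l$. Then
\[
v\Big(\bu-\sum_{\kappa\in\mathcal K}z^\kappa E_\kappa\bu\Big)<3.
\]
\end{prop}

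\begin{proof}
Assume the contrary. Put $C_4=4^m9^n$. Let $N=16C_4(2\Theta+1)$ in case (A), and $N=16C_4(2\Theta+1)M$ in case (B). Put $J=N(\Theta+3)$ and
\[
h_0=\hh(\bu)+4J\sum_l\delta_l\hh(y_l).
\]
In case (A) we have $J\le64C_4\Theta^2$, and in case (B) the sum is empty. So we can choose $\varepsilon_0$ such that $h_0\le1/(8C_4)$ and $\gamma h_0\le1$.

Let $\Omega\subset\mathbb R^n$ be the symmetric convex body defined by $|\omega(\mu)|\le\Theta$, $|\varphi(\mu)|\le J$ and $|\mu|\le J\Theta$. For $1\leq L\leq4$, let $\cM_L$ be the family of \emph{monomials}
\[
u_\nu y^az^\mu,\qquad1\le\nu\le M,\quad0\le a_l\le LJ\delta_l,\quad\mu\in L\Omega\cap\Z^n.
\]
We call $\mu$ the exponent of the monomial. Let $\cN\subset{}^*K$ be the $K$-span of $\cM_4$, and put $D=\dim\cN\ge1$.

Take a maximal set of lattice points of $4\Omega$ whose differences lie outside $\Omega$. Comparing volumes shows that it has at most $9^n$ elements. The corresponding translates of $\Omega$ cover $4\Omega\cap\Z^n$. Hence $\cM_4$ is covered by $C_4$ multiples of $\cM_1$, and
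\begin{equation}\label{eq:inner}
\dim\operatorname{span}\cM_1\ge D/C_4.
\end{equation}

\smallskip
\noindent\emph{Step 1: two inequalities from the subspace theorem.}
The family of all the $u_\nu y^a$ occurring in $\cM_4$ has height at most $h_0$. Let $e_p\ge0$ be the contribution of $p\in S$ to this height, so that $v_p(u_\nu y^az^\mu)\ge\omega^p(\mu)-e_p$.

Let $(x_j)$ be a basis of $\cN$ made of monomials, with exponents $\mu_j$, and let $(x'_j)$ be any basis. Since the $x_j$ are linearly independent over $K$, the sequence $(x_1,\ldots,x_D)$ avoids any finite union of proper subspaces along the ultrafilter. Fix $p\in S$. Apply (S) with the forms $x'_j$ at $p$ and the forms $x_j$ at the other places of $S$, and let $\varepsilon$ tend to $0$. Since the $\omega^p$ sum to zero, we get
\begin{equation}\label{eq:bases}
\sum_j\big(v_p(x'_j)-\omega^p(\mu_j)\big)\le(h_0-e_p)D.
\end{equation}

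We use the following observation. Let $(\cA_s)$ be an increasing and $(\cB_s)$ a decreasing family of subspaces with $\cA_s+\cB_s=\cN$ for all real $s$. Suppose that $\dim\cA_s=\#\{j:a_j<s\}$ and $\dim\cB_s=\#\{j:b_j\ge s\}$. Then
\[
\int\dim(\cA_s\cap\cB_s)\,ds=\int(\dim\cA_s+\dim\cB_s-D)\,ds=\sum_j(b_j-a_j).
\]

Let $\cA_s$ be spanned by the monomials of $\cM_4$ with $\omega(\mu)<s$, and put $\cB_s=\{x\in\cN:v(x)\ge s-h_0\}$. The space $\cB_s$ contains the monomials with $\omega(\mu)\ge s$. Applying \eqref{eq:bases} at $p_0$ to bases adapted to these two filtrations, we obtain
\begin{equation}\label{eq:defect}
\int\dim(\cA_s\cap\cB_s)\,ds\le2h_0D.
\end{equation}

If the $x'_j$ are also monomials, with exponents $\mu'_j$, then \eqref{eq:bases} and symmetry give $|\sum_j\omega^p(\mu'_j-\mu_j)|\le h_0D$ for every $p\in S$. Let $\cA'_s$ and $\cB'_s$ be spanned by the monomials of $\cM_4$ with $\varphi(\mu)<s$ and $\varphi(\mu)\ge s$, respectively. In case (A), we deduce that
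\begin{equation}\label{eq:defect2}
\int\dim(\cA'_s\cap\cB'_s)\,ds\le\gamma h_0D\le D.
\end{equation}

\smallskip
\noindent\emph{Step 2: a thin layer has small dimension.}
Let $\cT$ be spanned by the monomials of $\cM_3$ with $J\le\varphi(\mu)\le J+\Theta$. We claim that
\begin{equation}\label{eq:top}
(2\Theta+1)\dim\cT\le D/(8C_4).
\end{equation}
If $n=1$, then $\cT=0$. Let $n\ge2$. By rounding real vectors supported on the first two coordinates, we find $\kappa_0,\ldots,\kappa_{N-1}\in\Z^n$ with
\[
|\omega(\kappa_j)|\le1,\qquad|\varphi(\kappa_j)+j(\Theta+3)|\le1,\qquad|\kappa_j|\le2J+1.
\]
The spaces $\cT_j=z^{\kappa_j}\cT$ are spanned by monomials of $\cM_4$. The ranges of $\varphi$ on two consecutive ones are separated by a gap of length at least $1$.

For $s$ in the gap between $\cT_j$ and $\cT_{j-1}$, we have $\cT_j\cap\sum_{i<j}\cT_i\subset\cA'_s\cap\cB'_s$. In case (A), \eqref{eq:defect2} thus gives
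\[
N\dim\cT=\dim\sum_j\cT_j+\sum_j\dim\Big(\cT_j\cap\sum_{i<j}\cT_i\Big)\le2D.
\]

In case (B), let $Z$ be spanned by the $z^\mu$, where $\mu$ runs over the exponents defining $\cT$. Then $\dim\cT\le M\dim Z$. By the theorem on unit equations, $S$-units of ${}^*K$ that are pairwise nonproportional over $K$ are linearly independent over $K$. Choose $\nu$ with $u_\nu\ne0$. By (B), the sum of the spaces $u_\nu z^{\kappa_j}Z\subset\cN$ is direct, and so $N\dim\cT\le MD$. In both cases, \eqref{eq:top} follows.

\smallskip
\noindent\emph{Step 3: iterating the relation.}
For an integer $k$ with $|k|\le\Theta$, let $\cN_k$ be spanned by the monomials of $\cM_1$ with $k\le\omega(\mu)<k+1$. We claim that
\begin{equation}\label{eq:push}
\cN_k\subset\cA_{k-1}+\cB_{k+2}+\cT.
\end{equation}

Call a monomial \emph{active} if $k-1\le\omega(\mu)<k+2$ and $\varphi(\mu)<J$. Given an active monomial $u_\nu y^az^\mu$, multiply the $\nu$th entry of $\bu-\sum z^\kappa E_\kappa\bu$ by $y^az^\mu$. This expresses the monomial as a $K$-linear combination of monomials with exponents $\mu+\kappa$, $\kappa\in\mathcal K$, plus an error of valuation at least $\omega(\mu)+3-h_0\ge k+2-h_0$. By \eqref{eq:shift}, each new monomial either has $\omega<k-1$, or has its value of $\varphi$ increased by at least $1$.

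Start from a monomial defining $\cN_k$, and repeat this operation on all active monomials. The process stops after at most $2J$ rounds, and all the monomials produced belong to $\cM_3$. Hence the errors lie in $\cN$, and so in $\cB_{k+2}$. The remaining monomials are not active, so each of them lies in $\cA_{k-1}$, $\cB_{k+2}$ or $\cT$. This proves \eqref{eq:push}.

\smallskip
\noindent\emph{Step 4: conclusion.}
By \eqref{eq:push}, the elements $x\in\cN_k$ of the form $x'+x''$, with $x'\in\cA_{k-1}$ and $x''\in\cB_{k+2}$, form a subspace of codimension at most $\dim\cT$. Since $\cN_k\subset\cA_{k+1}\cap\cB_k$, we have $x'\in\cA_{k-1}\cap\cB_k$ and $x''\in\cA_{k+1}\cap\cB_{k+2}$. Therefore
\[
\dim\cN_k\le\dim\cT+\Big(\int_{k-1}^k+\int_{k+1}^{k+2}\Big)\dim(\cA_s\cap\cB_s)\,ds.
\]
Summing over $k$, and using \eqref{eq:inner}, \eqref{eq:defect} and \eqref{eq:top}, we obtain
\[
\frac D{C_4}\le\frac D{8C_4}+4h_0D\le\frac{5D}{8C_4},
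\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}

Group the $\xi_j$ according to the multiplicative dependence of the points $\alpha_j$. By (H), Lemma~\ref{lem:blocks} applies to each group. Discard the groups that contain only algebraic numbers, and choose a transcendence basis among the elements of each remaining group.

After renumbering, we obtain $n$ systems, with parameters $q_i$ and regular points $\beta_i$ that are pairwise multiplicatively independent. The $i$th system comes with a tuple $\theta_i$ of $t_i\ge1$ algebraically independent values, as in \S\ref{sec:one}. Put $\theta=(\theta_1,\ldots,\theta_n)$ and $t=\sum t_i$. We shall prove that
\begin{equation}\label{eq:goal}
|P(\theta)|\ge c(d)H(P)^{-Cd^{t}}
\end{equation}
for every nonzero $P$ with integer coefficients and degree at most $d$. This is trivial if $n=0$.

Let us first deduce the theorem. By \eqref{eq:goal}, $\theta$ is a transcendence basis of $\mathbb Q(\xi)$, so $t=\tau$. Fix a basis of $\mathbb Q(\xi)$ over $\mathbb Q(\theta)$, with $e$ elements. Choose a nonzero $B\in\Z[\theta]$ such that multiplication by each $B\xi_j$ has a matrix with entries in $\Z[\theta]$. If $P(\xi)\ne0$, the norm of $B^dP(\xi)$ is a nonzero integer polynomial in $\theta$, of degree $O(d)$ and with coefficients $O_d(H(P)^e)$. The other conjugates of $B^dP(\xi)$ are $O_d(H(P))$. Applying \eqref{eq:goal} to the norm gives the result.

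\smallskip
\noindent\emph{The data that do not depend on $d$.}
Apply Lemma~\ref{lem:orbit} to each system, and let $\cP_i$ be the resulting progression. Choose $K$ containing all the data, and $S$ such that the $\beta_i$ are $S$-units. The logarithmic embedding sends the $S$-units, modulo torsion, injectively onto a lattice. Hence the vectors $(\log\|\beta_i\|_p)_{p\in S}$ are pairwise nonproportional, and we can choose real numbers $\gamma_p$ such that the numbers
\begin{equation}\label{eq:phi}
\varphi_i=\sum_{p\in S}\gamma_p\frac{\log\|\beta_i\|_p}{\log\|\beta_i\|_{p_0}}
\end{equation}
have mutual differences at least $1$. If $n=1$, we take $\gamma_p=0$.

Order the systems so that $\varphi_1>\cdots>\varphi_n$. Put $\Phi=\max|\varphi_i|$ and $\Gamma=4+4\Phi$. Let $m$ be $n$ plus the total number of entries of the matrices $Y$ of the $n$ systems. Let $\varepsilon_0$ be given by Proposition~\ref{prop:sub} for $m$, $n$ and $\gamma=\sum|\gamma_p|$. In the rest of this subsection, implied constants depend only on these data.

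\smallskip
\noindent\emph{Choice of the parameters.}
Suppose that, for given $C$ and $d$, no $c(d)>0$ satisfies \eqref{eq:goal}. We shall show that $C=O(1)$. For every $\ell$, there is a nonzero $P_\ell$ of degree at most $d$ with
\[
|P_\ell(\theta)|\le(e^\ell H(P_\ell))^{-Cd^t}.
\]
Put $\lambda_\ell=(\ell+\log H(P_\ell))/\varepsilon_0$. Let $F\in{}^*\C$ be the sequence $(P_\ell(\theta))$. Let $\bu$ be the sequence of the coefficient vectors of the $P_\ell$, indexed by $(\nu_1,\ldots,\nu_n)$ with $\nu_i\in\mathbb N^{t_i}$ and $|\nu_i|\le d$. Then
\begin{equation}\label{eq:F}
\bu\ne0,\qquad\hh(\bu)\le\varepsilon_0,\qquad v(F)\ge\varrho\varepsilon_0Cd^t.
\end{equation}

Let $\varepsilon>0$ be small in terms of $d$. Apply Proposition~\ref{prop:pade} to the $i$th system, and give the index $i$ to the resulting objects. We take $\eta_i$ large in terms of $d$ and $\varepsilon$, and in particular such that $\delta_i\le\varepsilon\eta_i$.

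We now choose sequences $k_i=k_i(\ell)\in\cP_i$, successively for $i=1,\ldots,n$. We write $x_i$ and $z_i$ for the $i$th orbit point and its last coordinate at time $k_i$, and put
\[
\omega_i=v(z_i),\qquad N_i=\eta_i\omega_i,\qquad W_i=w_i\omega_i,\qquad W_{<i}=\sum_{j<i}W_j.
\]
Since $\cP_i$ is a fixed progression, we can choose $k_i$ so that
\begin{equation}\label{eq:scale}
\Gamma(1+W_{<i})\le N_i\ll1+W_{<i}.
\end{equation}
As $W_i\ll d^{t_i}N_i$, the sum $W=\sum W_i$ satisfies $1+W\ll d^t$. Let $\Theta\ll d^t$ be an integer with $\Theta\ge(1+\Phi)(4+2W)$. Since $\omega_i\ll d^t/\eta_i$, we have $(1+\Phi)\omega_i\le1$. Condition (A) holds by \eqref{eq:phi}.

For the $y_l$ of \S\ref{sec:sub}, we take the entries of the matrix part of each $x_i$, with exponent bound $\delta_i$, and the numbers $\Delta_i(x_i)^{-1}$, with exponent bound $1$. The latter are defined by Lemma~\ref{lem:orbit}. As $\hh(x_i)\ll\omega_i$, the sum of their heights, weighted by these bounds, is
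\[
\ll\sum_i(\delta_i+\varepsilon\eta_i)\omega_i\ll\varepsilon d^t.
\]
This is at most $\varepsilon_0\Theta^{-2}$ if $\varepsilon$ is small enough.

\smallskip
\noindent\emph{Combining the identities.}
Evaluate the $i$th identity \eqref{eq:pade} at $x_i$ and divide by $\Delta_i(x_i)$. We get
\[
{\rm I}=\Pi_i+\widetilde E_i^-+\widetilde E_i^+,\qquad\Pi_i=\Delta_i^{-1}a_i\g_i.
\]
Let these matrices act on the index $\nu_i$ of $\bu$. Since $\g_i(x_i)$ is the row of monomials in $\theta_i$, telescoping gives
\begin{equation}\label{eq:tele}
\bu-\sum_{i=1}^n\Pi_1\cdots\Pi_{i-1}(\widetilde E_i^-+\widetilde E_i^+)\bu=\Pi_1\cdots\Pi_n\bu=F\bigotimes_i\Delta_i^{-1}a_i.
\end{equation}
The right-hand side has valuation at least $v(F)-W-1$.

Regard $a_i$, $\g_i$ and $E_i^\pm$ as polynomials in $Y$ whose coefficients are Laurent series in $z_i$. The sum in \eqref{eq:tele} then expands as a convergent series $\sum_\kappa z^\kappa E_\kappa\bu$, with matrices $E_\kappa$ as in Proposition~\ref{prop:sub}. Every exponent that occurs satisfies $\omega_j\kappa_j\ge-W_j$ for all $j$.

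The terms with $\omega(\kappa)\ge4$ form a finite sum of such terms multiplied by convergent power series in $z_1,\ldots,z_n$. So their sum has valuation at least $4-2\varepsilon_0\geq3$.

Let $\mathcal K$ be the set of the other exponents, and let $\kappa\in\mathcal K$. Then $|\kappa|\le4+2W$, so $|\kappa|$ and $|\varphi(\kappa)|$ are at most $\Theta$. The exponents arising from $\widetilde E_i^+$ satisfy $\omega\ge N_i-W_{<i}\ge4$. Hence $\kappa$ arises from some $\widetilde E_i^-$, so that $\omega_i\kappa_i\le-N_i$ and $\kappa_j=0$ for $j>i$.

If $\omega(\kappa)>-3$, then $\sum_{j<i}\omega_j\kappa_j\ge N_i-3$. Since $1\le\varphi_j-\varphi_i\le2\Phi$ for $j<i$, we get from \eqref{eq:scale} that
\[
\varphi(\kappa)=\varphi_i\,\omega(\kappa)+\sum_{j<i}(\varphi_j-\varphi_i)\omega_j\kappa_j\ge-4\Phi+N_i-3-2\Phi W_{<i}\ge1.
\]
Thus \eqref{eq:shift} holds.

Proposition~\ref{prop:sub} and \eqref{eq:tele} now give $v(F)<W+4\ll d^t$. By \eqref{eq:F}, $C$ is bounded independently of $d$. Hence \eqref{eq:goal} holds for any larger $C$.\qed

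\section{Proof of Theorem \ref{thm:all}}

Without (H), the numbers \eqref{eq:phi} need not be distinct. We therefore use case (B) of Proposition~\ref{prop:sub}, which does not allow the variables $Y$.

We replace Lemma~\ref{lem:zero} by Nishioka's multiplicity estimate \cite[Theorem 4.3]{Ni}, in the form recalled in \cite[\S3]{Liou}. Let $t$ be the transcendence degree over $K(z)$ of the coordinates of a solution $\f$ of \eqref{eq:sys}. If $P$ has degree at most $N\geq1$ in $z$ and at most $d\geq1$ in the other variables, and if $P(z,\f(z))\ne0$, then this series has order $O(d^tN)$.

Let $\g$ be a row of monomials in $\f$ forming a $K(z)$-basis of the span of all monomials of degree at most $d$. Repeat the proof of \eqref{eq:codim} with $R=K(z)$, $\Lambda={\rm id}$ and $T'=0$. It shows that $\mathcal W$ is the whole space. So \eqref{eq:pade} holds for all large $\eta$, with $\Delta=1$, with no variable $Y$, and with $w=O(d^t\eta)$.

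Group the $\xi_j$ according to the multiplicative dependence of both the $q_j$ and the $\alpha_j$, and apply Lemma~\ref{lem:blocks}. After iterating the systems, we may assume that, for $i\ne j$, either $q_i$ and $q_j$ are multiplicatively independent, or $q_i=q_j$ and $\beta_i,\beta_j$ are multiplicatively independent. Let $t_i$ be the functional transcendence degree of the $i$th system, and put $\tau=\sum t_i$.

Add to \eqref{eq:phi} a real number $\gamma'_{q_i}$ depending only on $q_i$. For suitable $\gamma_p$ and $\gamma'_q$, the resulting $\varphi_i$ have mutual differences at least $1$. If $n=1$, we again take $\varphi_1=0$.

We follow \S\ref{sec:end} with $m=0$ and $\cP_i=\mathbb N$. Suppose that
\[
0<|P_\ell(\xi)|\le(e^\ell H(P_\ell))^{-Cd^\tau}
\]
for every $\ell$. Put $\lambda_\ell=2(\ell+\log H(P_\ell))/\varepsilon_0$, and choose the $k_i$ as in \eqref{eq:scale}. In $P_\ell(\xi)$, substitute $\f_i(\beta_i)=A_{i,k_i}(\beta_i)\f_i(z_i)$, and express the monomials in $\f_i$ in the basis $\g_i$. This gives
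\[
F:=(P_\ell(\xi))=\big(\g_1(z_1)\otimes\cdots\otimes\g_n(z_n)\big)\bu,\qquad\hh(\bu)\le\frac{\varepsilon_0}2+O_d\Big(\sum_i\omega_i\Big),
\]
and $\bu\ne0$ because $F\neq0$. For large $\eta_i$, we get $\hh(\bu)\le\varepsilon_0$.

It remains to check (B). Assume that $z^\mu\in K$. For each value $q$ of the parameters, let $\mu^{(q)}$ be the part of $\mu$ supported on the indices $i$ with $q_i=q$. For these indices, the differences of the $k_i$ are constant along the ultrafilter. So $z^{\mu^{(q)}}=\sigma_q^{\,q^{k(q)}}$, where $\sigma_q\in K$ is an $S$-unit and $k(q)$ is the least of these $k_i$.

For any homomorphism $\chi$ from the $S$-units to $\Z$, the sequence $\sum_q\chi(\sigma_q)q^{k(q)}$ is then constant. The sequences $1$ and $q^{k(q)}$ are pairwise nonproportional, because $k(q)\to\infty$ and the $q$ are pairwise multiplicatively independent. By the theorem on unit equations, they are linearly independent. Hence all $\chi(\sigma_q)$ vanish, and each $\sigma_q$ is a root of unity. It follows that $\omega^p(\mu^{(q)})=0$ for all $p$ and $q$, and so $\varphi(\mu)=0$.

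The end of \S\ref{sec:end} now applies unchanged and gives $v(F)\ll d^\tau$. Hence $C$ is bounded independently of $d$, which proves the inequality.

Finally, let $\xi$ be a transcendental element of the field generated by the $M$-values, and let $P\in\Z[X]$ be nonzero of degree at most $d$. Clearing the denominator of $\xi$ turns $P(\xi)$ into an integer polynomial in fixed $M$-values, of degree $O(d)$ and with coefficients $O_d(H(P))$. So Mahler's exponent $w_d(\xi)$ is finite for every $d$, and $\xi$ is not a $U$-number.\qed

\begin{thebibliography}{99}

\bibitem{AB07} B. Adamczewski and Y. Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. 165 (2007), 547--565.

\bibitem{AB11} B. Adamczewski and Y. Bugeaud, \emph{Nombres r\'eels de complexit\'e sous-lin\'eaire: mesures d'irrationalit\'e et de transcendance}, J. reine angew. Math. 658 (2011), 65--98.

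\bibitem{Ann} B. Adamczewski and C. Faverjon, \emph{Mahler's method in several variables and finite automata}, Ann. of Math.; arXiv:2012.08283. Numbering as cited in \cite{Add}.

\bibitem{Add} B. Adamczewski and C. Faverjon, \emph{Addendum to: Mahler's method in several variables and finite automata}, Ann. of Math. Numbering of the arXiv version, July 2024.

\bibitem{EM} B. Adamczewski and C. Faverjon, \emph{Algebraic independence measures for values of $E$-functions and $M$-functions}, arXiv:2502.09999.

\bibitem{Liou} B. Adamczewski and C. Faverjon, \emph{A Liouville-type inequality for values of Mahler $M$-functions}, arXiv:2604.08208.

\bibitem{Disj} B. Adamczewski and C. Faverjon, \emph{Linear disjointness and values of Mahler $M$-functions}, arXiv:2611.12396.

\bibitem{Be91} P.-G. Becker, \emph{Effective measures for algebraic independence of the values of Mahler type functions}, Acta Arith. 58 (1991), 239--250.

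\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{Ch} G. V. Chudnovsky, \emph{On some applications of Diophantine approximations}, Proc. Nat. Acad. Sci. USA 81 (1984), 1926--1930.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{$S$-unit points on analytic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 76--92.

\bibitem{GX} D. Ghioca and J. Xie, \emph{The dynamical Mordell--Lang conjecture for skew-linear self-maps}, with an appendix by M. Wibmer, Int. Math. Res. Not. (2020); arXiv:1803.03871.

\bibitem{Ng} Q.-K. Nguyen, \emph{Transcendence and measures via the refined Diophantine exponent}, arXiv:2605.30606.

\bibitem{Ni91} Ku. Nishioka, \emph{Algebraic independence measures of the values of Mahler functions}, J. reine angew. Math. 420 (1991), 203--214.

\bibitem{Ni} Ku. Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Math. 1631, Springer, 1996.

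\bibitem{Ph} P. Philippon, \emph{Crit\`eres pour l'ind\'ependance alg\'ebrique}, Publ. Math. IH\'ES 64 (1986), 5--52.

\bibitem{RV} M. Ru and P. Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. 127 (1997), 51--65.

\end{thebibliography}

\end{document}
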